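\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Sg}{\mathcal S_\Gamma}
\newcommand{\Hh}{\mathcal H}
\newcommand{\bp}{\mathbf p}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\title[The singular set for anisotropic equations]{The singular set of solutions to anisotropic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

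\begin{document}

\begin{abstract}
We describe the discontinuities of bounded weak solutions to the anisotropic $p$-Laplace and Trudinger equations with measurable coefficients. In the plane, if $p_1\ne p_2$ and $1/p_1+1/p_2>1$, a set is the singular set of a stationary solution if and only if it is countable, and every discontinuity is a jump. In every dimension and for all exponents, the singular set is null for an anisotropic Hausdorff measure whose codimension is the harmonic mean $p$ of the exponents. If $N\ge3$, $p<N$ and the smallest exponent is simple, this bound is optimal, in every open set at once. In particular, positive solutions of the anisotropic Trudinger equation, which obey Harnack's inequality, can be discontinuous on a dense set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main results}

\subsection{Introduction}
Let $\Omega\subset\R^N$, $N\ge2$, be open and bounded, and let $1<p_1\le\dots\le p_N<\infty$. The anisotropic version of Trudinger's equation \cite{Tru} is
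\begin{equation}\label{par}
u_t-\sum_{i=1}^ND_iA_i(x,t,u,Du)=0,\qquad u\ge0,\qquad\text{in }\Omega_T=\Omega\times(0,T),
\end{equation}
where the $A_i$ are Carath\'eodory functions with
\begin{equation}\label{struct}
A_i(x,t,s,\xi)\,\xi_i\ge K_1s^{2-p_i}|\xi_i|^{p_i},\qquad |A_i(x,t,s,\xi)|\le K_2s^{2-p_i}|\xi_i|^{p_i-1}.
\end{equation}
Ciani, Henriques, Savchenko and Skrypnik \cite{CHSS} proved a Harnack inequality for \eqref{par}--\eqref{struct} for all exponents. They obtained H\"older continuity only when $p_N-p_1$ is below a threshold that depends on the data. This restriction is inherited from the anisotropic $p$-Laplace operator, for which continuity is a long-standing question already in the stationary case
\begin{equation}\label{ell}
\sum_{i=1}^ND_i\big(a_i(x)|D_iu|^{p_i-2}D_iu\big)=0\quad\text{in }\Omega,\qquad a_i\text{ measurable},\quad\Lambda^{-1}\le a_i\le\Lambda .
\end{equation}
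The two problems are linked. A bounded solution of \eqref{ell}, raised by a constant so that $u\ge1$, solves \eqref{par}--\eqref{struct} with $A_i=a_i(x)(s/u(x))^{2-p_i}|\xi_i|^{p_i-2}\xi_i$.

We show that the restriction on the gap cannot be removed, and we determine what takes the place of continuity. Write $u^*$ and $u_*$ for the essential upper and lower limits of $u$ at a point, and set
\[
[u]=u^*-u_*,\qquad \Sigma=\Sigma(u)=\{[u]>0\}.
\]
We call $\Sigma$ the \emph{singular set}. It consists of the points where no representative of $u$ is continuous. We ask how large it can be, and how $u$ behaves there.

\subsection{Main Results}
Let $p$ be the harmonic mean of the $p_i$. We denote by $\Hh^s$ and $\dim$ the Euclidean Hausdorff measure and dimension. Their counterparts in the geometry of the equation are $\Hh^s_\bp$ and $\dim_\bp$ (Section \ref{sec:not}); one has $\dim_\bp\R^N=N$ and $\dim_\bp\R^{N+1}=N+p$. If $p<N$, define the integer $\ell\in[1,N-1]$ and the number $\kappa\in[\ell,\ell+1)$ by
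\[
\sum_{i\le\ell}\frac1{p_i}\le1<\sum_{i\le\ell+1}\frac1{p_i},\qquad \kappa=\ell+p_{\ell+1}\Big(1-\sum_{i\le\ell}\frac1{p_i}\Big).
\]
For equal exponents, $\kappa=p$. We begin with an upper bound that holds for all exponents.

\begin{theorem}\label{th:size}
\textup{(i)} If $u$ is a non-negative local weak solution of \eqref{par}--\eqref{struct}, then $\Hh^N_\bp(\Sigma)=0$.

\textup{(ii)} Let $u$ be a locally bounded weak solution of \eqref{ell}. If $p\ge N$, then $\Sigma=\emptyset$. If $p<N$, then $\Hh_\bp^{N-p}(\Sigma)=0$ and $\Hh^{N-\kappa}(\Sigma)=0$.
\end{theorem}

These are the bounds that finiteness of the energy suggests. In dimension three and higher they cannot be improved, however small the anisotropy.

\begin{theorem}\label{th:sharp}
Let $N\ge3$, $p_1<p_2$ and $p<N$. For every $\e>0$ there are coefficients as in \eqref{ell} and a bounded weak solution $u$ such that
\[
\dim_\bp(\Sigma\cap\Oo)>N-p-\e,\qquad \dim(\Sigma\cap\Oo)>N-\kappa-\e
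\]
for every non-empty open set $\Oo\subset\Omega$. Raised by a constant, $u$ is a positive solution of an equation \eqref{par}--\eqref{struct}, and its singular set has $\dim_\bp>N-\e$ in every non-empty open subset of $\Omega_T$.
\end{theorem}

The plane is different. There the bound of Theorem \ref{th:size}(ii) is far from optimal, and singular sets admit an exact description.

\begin{theorem}\label{th:plane}
Let $N=2$, $p_1<p_2$ and $1/p_1+1/p_2>1$. A set $E\subset\Omega$ is the singular set of a bounded weak solution of some equation \eqref{ell} if and only if $E$ is at most countable. Moreover, there is $\theta=\theta(p_1,p_2,\Lambda)<1$ such that every locally bounded solution satisfies
\begin{equation}\label{gap}
\limsup_{x\to y,\ x\ne y}[u](x)\le\theta\,[u](y)\qquad\text{for all }y\in\Omega.
\end{equation}
\end{theorem}

For the remaining planar exponents $\Sigma$ is empty, by Theorem \ref{th:size} or by the isotropic theory. Our last result concerns the nature of the singularities. It covers the plane, and also a range of exponents in every dimension.

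\begin{theorem}\label{th:jump}
Let $p_1<p_2$, and assume that $p_2=p_N$ or that $\sum_{i\ge2}1/p_i\le1$. Let $u$ be a locally bounded weak solution of \eqref{ell}. At every $y\in\Omega$ there are numbers $u^\pm(y)$ such that $u^*(x)$ and $u_*(x)$ tend to $u^\pm(y)$ as $x\to y$ with
\begin{equation}\label{approach}
\pm(x_1-y_1)>0,\qquad |x_j-y_j|^{p_j}=o(|x_1-y_1|^{p_1})\quad(j\ge2).
\end{equation}
Furthermore $\{u^+(y),u^-(y)\}=\{u^*(y),u_*(y)\}$.
\end{theorem}

Condition \eqref{approach} includes every non-tangential approach to the hyperplane $\{x_1=y_1\}$. Thus each singularity is a jump across this hyperplane, and each line parallel to $e_1$ meets $\Sigma$ in a countable set. Planar solutions resemble monotone functions of one variable: their discontinuities are jumps, which form an arbitrary countable set. For $N\ge3$ and exponents $(2-\eta,2,\dots,2)$ with $\eta$ small, the discontinuities are still jumps, but they can have Euclidean dimension close to $N-2$ in every open set.

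\subsection{Novelty and Significance}
Giaquinta \cite{Gia} and Marcellini \cite{Mar} found unbounded solutions when the exponents are far apart. For bounded solutions, the earlier results we know of are continuity theorems under additional hypotheses. They require a small gap \cite{DGV,CHSS}, a limiting relation between exponents and dimension \cite{CHS}, a part of the operator without coefficients \cite{LS,LSV}, or constant coefficients \cite{BB}. Semicontinuous representatives are constructed in \cite{Liao,CGS}. Fractal singular sets occur for integrands whose growth changes from point to point \cite{FMM,BDS}. In our examples the growth is the same at all points, and $u$ is the unique minimizer of $\int_\Omega\sum_ia_i|D_iv|^{p_i}/p_i\,dx$ with boundary datum $x_1$.

The examples are consistent with \cite{DGV,CHSS}, where the admissible gap depends on the ellipticity ratio. They show that this dependence is necessary. The two-exponent results of \cite{DMV,PRV} are sometimes quoted with no restriction on the coefficients (see \cite[Section 2]{DGV} and \cite[Table 1]{Adi}). We have not examined their precise hypotheses, but Theorem \ref{th:plane} excludes a statement of that generality.

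Theorem \ref{th:size} is proved by standard means. The substance of the paper is in Theorems \ref{th:sharp}--\ref{th:jump}. All of these assume $p_1<p_2$, and all our examples are stationary. We do not determine the optimal dimension for every exponent vector with $p_1=p_2$, nor for time-dependent coefficients when $N=2$ or $p\ge N$.

\subsubsection{The Method}
Near an extremal value of $u$, the intrinsic boxes of the equation become long in the direction $e_1$. The role of this direction is familiar from \cite{LS,DMV}. We use it to show that a blow-up at a singular point attains its supremum along one half-line and its infimum along the opposite one. In the plane, two singular points of full strength would then bound a strip that no flux can enter or leave, and this is impossible.

For the examples we first prescribe $u$. We then correct its flux by a field tangent to the level sets, which carries the excess flux away from a Cantor set. When $N\ge3$ this field can pass around the Cantor set. Diagonal coefficients are produced by convex integration, following \cite{MS,AFS}. The laminate we use belongs to the circle of ideas of \cite{MSp}.

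\subsubsection{Structure of the paper}
Sections \ref{sec:not}--\ref{sec:DG} contain notation and basic estimates. Theorem \ref{th:size} is proved in Section \ref{sec:size}, Theorem \ref{th:jump} in Section \ref{sec:jump}, and the necessity part of Theorem \ref{th:plane} in Section \ref{sec:plane}. The examples are built in Sections \ref{sec:block} and \ref{sec:ex}. The Appendix contains the lemmas on laminates.

\section{Notation}\label{sec:not}

\subsection{Indexes}
The index $i$ runs over $1,\dots,N$ and the index $j$ over $2,\dots,N$. We write $x=(x_1,z)$ with $z=(z_2,\dots,z_N)$, and
\[
\frac1p=\frac1N\sum_i\frac1{p_i},\qquad p_i'=\frac{p_i}{p_i-1},\qquad \Phi(\xi)=\sum_i|\xi_i|^{p_i},\qquad\Psi(\sigma)=\sum_i|\sigma_i|^{p_i'}.
\]
The \emph{data} are $N$, the exponents and the structure constants. The letter $\gamma$ stands for constants depending on the data. Inequalities between measurable functions hold almost everywhere.

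\subsection{Geometry}
We use the cubes and cylinders
\[
\K_r(y)=\prod_i\{|x_i-y_i|<r^{p/p_i}\},\qquad \Q_r(y,s)=\K_r(y)\times(s-r^p,s+r^p),
\]
and omit the centre when it is the origin. These are the balls of the metric $\max_i\{|x_i|^{p_i/p_N},|t|^{1/p_N}\}$. The measure $\Hh^s_\bp$ is defined by covering with such sets and giving each the weight $r^s$. For $\omega,\lambda>0$, the \emph{intrinsic box} is
\[
\B(y;\omega,\lambda)=\prod_i\{|x_i-y_i|<\omega\lambda^{-1/p_i}\},
\]
and $\frac12\B$ is the concentric box with halved sides. The \emph{blow-ups} of $u$ at $y$ are the functions $u_r(x)=u\big((y_i+r^{p/p_i}x_i)_i\big)$. In the parabolic case time is rescaled by $r^p$.

\section{Functional Setting and Auxiliary Results}

\subsection{Definition of weak solution}
Let $W^{1,\bp}$ be the space of $u\in W^{1,1}$ with $D_iu\in L^{p_i}$. Equation \eqref{ell} is meant in the sense of distributions, for $u\in W^{1,\bp}_{loc}$. It is convenient to work in a larger class. We write $u\in\Sg(\Omega)$ if $u\in W^{1,\bp}_{loc}\cap L^\infty_{loc}$ and there is a field $\sigma$, with $\sigma_i\in L^{p_i'}_{loc}$, such that
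\begin{equation}\label{class}
\dive\sigma=0,\qquad \Phi(Du)+\Psi(\sigma)\le\Gamma\,\sigma\cdot Du .
\end{equation}
Locally bounded solutions of \eqref{ell} belong to $\Sg$ with $\Gamma=\Lambda+\Lambda^{1/(p_1-1)}$. Note that $\sigma=0$ where $Du=0$. By mollification, compactly supported functions in $W^{1,\bp}$ are admissible test functions. The class $\Sg$ is invariant under
\begin{equation}\label{scale}
u\longmapsto c\pm\omega^{-1}u\big((y_i+\omega\lambda^{-1/p_i}x_i)_i\big).
\end{equation}

For \eqref{par} we use the definition in \cite{CHSS}. It requires $u\in C_{loc}(0,T;L^{p_N'}_{loc})$, and that $D_iu^{1/(p_N-1)}$ and $D_iu^{1/(p_i-1)}$ belong to $L^{p_i}_{loc}(\Omega_T)$. The gradient $Du$ is defined through the chain rule.

\subsection{Local Energy Estimates}
Let $u\in\Sg$, $k\in\R$, $w=(u-k)_+$, and let $\zeta\in C^\infty_c$ with $0\le\zeta\le1$. Testing \eqref{class} with $w\zeta^{p_N}$ and using Young's inequality gives
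\begin{equation}\label{cacc}
\int_{\{u>k\}}\big(\Phi(Du)+\Psi(\sigma)\big)\zeta^{p_N}dx\le\gamma\sum_i\int w^{p_i}|D_i\zeta|^{p_i}dx .
\end{equation}
From \cite{CHSS} we take the local upper bound, the energy estimates and the De Giorgi lemma for \eqref{par}, in the following form.

\begin{lemma}[\cite{CHSS}]\label{lem:cited}
Non-negative local weak solutions of \eqref{par}--\eqref{struct} are locally bounded. Let $u$ be such a solution in a neighbourhood of $\overline{\Q_1}$, and let $v=u^{1/(p_N-1)}$.

\textup{(a)} For $l>0$ and $\zeta\in C_c^\infty(\Q_1)$ with $0\le\zeta\le1$,
\begin{multline*}
\sup_t\int(v+l)^{p_N-2}(v-l)_+^2\zeta^{p_N}dx+\sum_i\iint v^{p_N-p_i}|D_i(v-l)_+|^{p_i}\zeta^{p_N}dxdt\\
\le\gamma\iint\Big((v+l)^{p_N-2}(v-l)_+^2|\zeta_t|+\sum_iv^{p_N-p_i}(v-l)_+^{p_i}|D_i\zeta|^{p_i}\Big)dxdt .
\end{multline*}

\textup{(b)} For each $a\in(0,1)$ there is $\nu>0$, depending on $a$ and the data, with the following property. If $k>0$ and $|\{u\le k\}\cap(\K_1\times(-\frac34,\frac14))|\le\nu$, then $u\ge ak$ in $\K_{1/2}\times(-\frac14,\frac14)$.
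\end{lemma}

\section{A De Giorgi-type Lemma}\label{sec:DG}

\begin{lemma}\label{lem:DG}
Let $0\le w\le1$ in $\Q_1$. Suppose that, for all $k\ge0$ and all $\zeta\in C^\infty_c(\Q_1)$ with $0\le\zeta\le1$,
\begin{equation}\label{DGclass}
\sup_t\int(w-k)_+^2\zeta^{p_N}dx+\iint\Phi(D(w-k)_+)\zeta^{p_N}dxdt\le\Gamma_0(1+\|\zeta\|_{C^1})^{p_N}|\{w>k\}\cap\supp\zeta|.
\end{equation}
For every $\e>0$ there is $\nu>0$, depending on $\e$, $\Gamma_0$ and the data, such that $|\{w>0\}|\le\nu$ implies $w\le\e$ in $\frac12\Q_1$.
\end{lemma}

\begin{proof}
Put $k_n=\e(1-2^{-n})$, $Q_n=(\frac12+2^{-n-1})\Q_1$ and $Y_n=|\{w>k_n\}\cap Q_n|$. Choose $\zeta_n\in C_c^\infty(Q_n)$ equal to $1$ on $Q_{n+1}$, with $\|\zeta_n\|_{C^1}\le\gamma2^n$, and let $f=(w-k_n)_+\zeta_n^{p_N}$. Since $|\xi|\le N+\Phi(\xi)$, inequality \eqref{DGclass} bounds $\sup_t\int f^2$ and $\iint|Df|$ by $\gamma\Gamma_02^{np_N}Y_n$. H\"older's inequality and the embedding $W^{1,1}_0\subset L^{N/(N-1)}$ give
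\[
(\e2^{-n-1})^{1+\frac2N}Y_{n+1}\le\iint f^{1+\frac2N}\le\gamma\Big(\sup_t\int f^2\Big)^{\frac1N}\iint|Df|\le\gamma\big(\Gamma_02^{np_N}Y_n\big)^{1+\frac1N}.
\]
Hence $Y_n\to0$ if $Y_0$ is small enough.
\end{proof}

A time-independent $w$ with $0\le w\le 1$, whose truncations obey \eqref{cacc}, satisfies \eqref{DGclass}. Indeed, the first term of \eqref{DGclass} is then at most $p_N\iint(w-k)_+^2|\zeta_t|$. Rescaling by \eqref{scale}, we obtain the following.

\begin{corollary}\label{cor:DG}
For every $\e>0$ there is $\nu(\e)\in(0,1)$, depending also on the data, with the following property. Let $u\in\Sg(\B)$, where $\B=\B(y;\omega,\lambda)$. If $u\le k+\omega$ in $\B$ and $|\{u>k\}\cap\B|\le\nu(\e)|\B|$, then $u\le k+\e\omega$ in $\frac12\B$. The only property of $u$ that is used is the bound on $\Phi(Du)$ in \eqref{cacc}, at levels $\ge k$.
\end{corollary}

The next lemma shows that singularities survive in limits.

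\begin{lemma}\label{lem:comp}
Let $u_n\in\Sg(\Omega_n)$ be uniformly bounded, and assume that each compact set lies in $\Omega_n$ for large $n$. A subsequence converges in $L^1_{loc}$ to some $U\in\Sg(\R^N)$. Along any such subsequence, $x^n\to x$ implies
\begin{equation}\label{semi}
\limsup_n u_n^*(x^n)\le U^*(x),\qquad\liminf_n (u_n)_*(x^n)\ge U_*(x).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cacc}, along a subsequence $u_n\to U$ in every $L^q_{loc}$ with $q<\infty$, while $Du_n$ and $\sigma_n$ converge weakly in their natural spaces to $DU$ and to a divergence-free field $\sigma$. For $0\le\zeta\in C_c^\infty$,
\[
\int\zeta\,\sigma_n\cdot Du_n=-\int u_n\,\sigma_n\cdot D\zeta\longrightarrow-\int U\sigma\cdot D\zeta=\int\zeta\,\sigma\cdot DU .
\]
Weak lower semicontinuity now gives \eqref{class} for $(U,\sigma)$.

Let $k>U^*(x)$, and fix $\omega>0$ with $u_n\le k+\omega$ for all $n$. For large $\lambda$ the essential supremum of $U$ on $\B=\B(x;\omega,\lambda)$ is below $k$. Therefore $|\{u_n>k\}\cap\B|\to0$. By Corollary \ref{cor:DG}, for any $\e>0$ we have $u_n\le k+\e\omega$ in $\frac12\B$ for large $n$. This proves the first inequality in \eqref{semi}, and the second is symmetric.
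\end{proof}

\section{The Size of the Singular Set}\label{sec:size}

Here we prove Theorem \ref{th:size}. We use the density lemma \cite[Section 2.4.3]{EG}: if $f\in L^1_{loc}(\R^N)$ and $0<s<N$, then $r^{-s}\int_{\K_r(y)}|f|\to0$ for $\Hh^s_\bp$-almost every $y$. Its proof needs only Lebesgue differentiation and Vitali's covering lemma, so it applies in our metric. It holds likewise for cylinders in $\R^{N+1}$, with $0<s<N+p$.

\subsection{The stationary case}
We prove (ii) for all $u\in\Sg(\Omega)$. Suppose that
\[
r^{p-N}\int_{\K_r(y)}\Phi(Du)\,dx\to0\qquad\text{as }r\to0.
\]
Then $\Phi(Du_r)\to0$ in $L^1_{loc}$, so every limit of the blow-ups is a constant $c$. By \eqref{semi}, $u^*(y)\le c\le u_*(y)$, that is, $y\notin\Sigma$. The assumption holds everywhere if $p\ge N$, and $\Hh^{N-p}_\bp$-almost everywhere if $p<N$.

For $r\le1$, the set $\K_r$ is covered by at most $\gamma\prod_{i>\ell+1}(r^{p/p_i}/\rho)$ Euclidean cubes of side $\rho=r^{p/p_{\ell+1}}$. By the definition of $\kappa$, this number multiplied by $\rho^{N-\kappa}$ equals $\gamma r^{N-p}$. Hence $\Hh^{N-\kappa}(\Sigma)=0$.

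\subsection{The parabolic case}
Let $f=\sum_i|D_iu^{1/(p_i-1)}|^{p_i}\in L^1_{loc}(\Omega_T)$. It suffices to prove that $(y,s)\notin\Sigma$ whenever $r^{-N}\iint_{\Q_r(y,s)}f\to0$.

The blow-ups $u_r$ solve equations with the same structure \eqref{struct}. They are bounded by some $M$, and $D_iu_r^{1/(p_i-1)}\to0$ in $L^{p_i}(\Q_1)$. By \eqref{struct} their fluxes tend to zero in $L^1(\Q_1)$. So does $Du_r^{1/(p_1-1)}$, because $u_r$ is bounded and $p_1\le p_i$.

Fix $\varphi\in C_c^\infty(\K_1)$ with integral one, and let $m_r(t)=\int u_r\varphi\,dx$. Poincar\'e's inequality on time slices and the uniform continuity of $t\mapsto t^{p_1-1}$ on bounded sets give $u_r-m_r\to0$ in $L^1(\Q_1)$. Testing the equation with $\varphi$ shows that the oscillation of $m_r$ on $(-1,1)$ tends to zero. Thus, along a subsequence, $u_r\to c$ in $L^1(\Q_1)$ for a constant $c\ge0$.

Let $k>c$. On $\{u_r>k\}$ the weights in Lemma \ref{lem:cited}(a) lie between positive constants depending on $k$ and $M$. Therefore
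\[
w=M^{-1/(p_N-1)}\big(u_r^{1/(p_N-1)}-k^{1/(p_N-1)}\big)_+
\]
satisfies \eqref{DGclass} uniformly in $r$. Since $|\{w>0\}|\to0$, Lemma \ref{lem:DG} gives $u^*(y,s)\le k$. Hence $u^*(y,s)\le c$. If $c>0$, Lemma \ref{lem:cited}(b) with $k\uparrow c$ and $a\uparrow1$ gives $u_*(y,s)\ge c$; if $c=0$ this is trivial. \qed

\section{Singularities are Jumps}\label{sec:jump}

In this section the exponents are as in Theorem \ref{th:jump}. A \emph{half-line} is an open half-line parallel to $e_1$.

\subsection{Propagation of extrema}

\begin{lemma}\label{lem:prop}
Let $U\in\Sg(\R^N)$, $U\le M$ and $U^*(y)=M$. Then $U^*=M$ on at least one of the two half-lines issuing from $y$.
\end{lemma}

\begin{proof}
Let $y=0$. If the claim fails, there are $a<0<b$ and $\rho,\omega_0>0$ such that $U\le M-\omega_0$ in the Euclidean cubes of half-side $\rho$ centred at $ae_1$ and $be_1$. Put $L=(b-a)/\nu(\frac12)$. For $\omega\le\omega_0$ consider $\B=\B(0;\omega,(\omega/L)^{p_1})$. Its half-sides are $L$ and $L^{p_1/p_j}\omega^{1-p_1/p_j}$. Since $p_j>p_1$, we can fix $\omega$ so that the latter are all less than $\rho$.

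Define $V=\max\{U,M-\omega\}$ in $\B\cap\{a<x_1<b\}$, and $V=M-\omega$ in the rest of $\B$. Near $x_1=a$ and $x_1=b$ we have $V=M-\omega$. Hence $(V-k)_+\zeta^{p_N}$ is an admissible test function for $k\ge M-\omega$, and $V$ satisfies \eqref{cacc} at these levels. Moreover $|\{V>M-\omega\}|\le\nu(\frac12)|\B|$. Corollary \ref{cor:DG} gives $V\le M-\omega/2$ in $\frac12\B$, which contradicts $U^*(0)=M$.
\end{proof}

\begin{lemma}\label{lem:noline}
Let $U\in\Sg(\R^N)$ and $m\le U\le M$, with $m<M$. There is no half-line on which $U^*=M$ and $U_*=m$.
\end{lemma}

\begin{proof}
If $\sum_j1/p_j\le1$, then $N-p\le p/p_1$. A half-line has infinite $\Hh_\bp^{p/p_1}$ measure, so by Section \ref{sec:size} it cannot lie in $\Sigma(U)$.

Let $p_2=p_N$, and suppose that such a half-line exists. By \eqref{scale} we may take $m=0$ and $M=1$. Since $U^*=1$ on the half-line, Corollary \ref{cor:DG} gives
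\begin{equation}\label{dens}
|\{U>\tfrac12\}\cap\K_1(y)|\ge\nu(\tfrac14)|\K_1|\qquad\text{for all $y$ on it.}
\end{equation}
Let $\omega=2^{-n}$ and $L=\omega^{1-p_N/p_1}\ge1$. Take $\B=\B(y;\omega,\omega^{p_N})$ with $y$ far along the half-line. Its half-sides are $L,1,\dots,1$. Cover it by a tube $T$ made of $\lceil L\rceil$ consecutive cubes as in \eqref{dens}. For $\omega\le k\le\frac12$, inequality \eqref{cacc} applied to $-U$ gives
\[
\int_T\Phi(D(k-U)_+)\le\gamma(k^{p_1}L^{-p_1}+k^{p_N})|T|\le\gamma k^{p_N}|T|.
\]
Hence $\int_T|D(k-U)_+|^{p_1}\le\gamma k^{p_1}|T|$. We apply De Giorgi's isoperimetric inequality \cite[Chapter I]{DiB} in each cube, use \eqref{dens}, and sum over the cubes. This yields
\[
|\{U<k/2\}\cap T|\le\frac\gamma k\int_{T\cap\{k/2<U<k\}}|DU|\le\gamma|T|^{1/p_1}|\{k/2<U<k\}\cap T|^{1/p_1'}.
\]
Raise this to the power $p_1'$ and add over $k=2^{-1},\dots,2^{1-n}$. We obtain $|\{U<\omega\}\cap\B|\le\gamma(n-1)^{-1/p_1'}|\B|$. For large $n$, Corollary \ref{cor:DG} gives $U\ge\omega/2$ in $\frac12\B$, which contradicts $U_*(y)=0$.
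\end{proof}

\subsection{Rigidity of blow-ups}

\begin{propo}\label{pr:rigid}
Let $U\in\Sg(\R^N)$ and $m\le U\le M$, with $m<M$. Suppose that $U^*(y)=M$ and $U_*(y)=m$. Then $U^*=U_*=M$ on one half-line issuing from $y$, and $U^*=U_*=m$ on the other.
\end{propo}

\begin{proof}
By Lemma \ref{lem:prop}, $U^*=M$ on a half-line from $y$. Suppose that $m'=U_*(y')<M$ at a point $y'$ of this half-line, and let $V$ be a limit of blow-ups of $U$ at $y'$. Then $m'\le V\le M$. By \eqref{semi}, $V^*=M$ on the whole $x_1$-axis and $V_*(0)=m'$. Lemma \ref{lem:prop}, applied to $-V$, gives a half-axis on which $V_*=m'$. This contradicts Lemma \ref{lem:noline}. So $U^*=U_*=M$ on the half-line. In the same way $U^*=U_*=m$ on a half-line from $y$, which must be the opposite one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:jump}]
We may assume that $m=u_*(y)<M=u^*(y)$. Redefine $u$ as zero outside a small neighbourhood of $y$. The curve $r\mapsto u_r$ is continuous in $L^1_{loc}(\R^N)$, and it is precompact as $r\to0$. Its set $\mathcal L$ of limit points as $r\to0$ is therefore connected.

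By Lemma \ref{lem:comp}, each $U\in\mathcal L$ satisfies the hypotheses of Proposition \ref{pr:rigid} at the origin. In particular $U^*(e_1)=U_*(e_1)\in\{m,M\}$. By \eqref{semi} this value depends continuously on $U\in\mathcal L$, so it is a constant $u^+(y)$. The value at $-e_1$ is the other element of $\{m,M\}$, and we call it $u^-(y)$.

Let $x^n\to y$ as in \eqref{approach}, and define $r_n$ by $r_n^{p/p_1}=|x_1^n-y_1|$. In the variables of $u_{r_n}$, the points $x^n$ tend to $\pm e_1$. Every subsequence of $u_{r_n}$ has a further subsequence converging to an element of $\mathcal L$. By \eqref{semi}, both $u^*(x^n)$ and $u_*(x^n)$ tend to $u^\pm(y)$.
\end{proof}

\section{Countability in the Plane}\label{sec:plane}

Let $N=2$, $p_1<p_2$ and $p<2$. We prove \eqref{gap} in the class $\Sg$. It implies that $\Sigma$ is countable. Indeed, by \eqref{gap} each $y\in\Sigma$ is the unique maximum point of $[u]$ in some disc with rational centre and radius.

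Since $[u]$ is upper semicontinuous, \eqref{gap} is trivial where $[u]=0$. Suppose that it fails for every $\theta<1$. After \eqref{scale}, we have $u_n\in\Sg$ with $u_n^*(0)=1$ and $(u_n)_*(0)=0$, and with $[u_n]>1-1/n$ at points arbitrarily close to the origin but different from it. Choose such a point close enough, and blow up so that it becomes a point $x^n\in\partial\K_1$ and $-1/n\le u_n\le1+1/n$ in $\K_n$. Lemma \ref{lem:comp} gives $U\in\Sg(\R^2)$, with flux $\sigma$, and a point $\bar x\ne0$ such that
\[
0\le U\le1,\qquad U^*=1\ \text{ and }\ U_*=0\quad\text{at both }0\text{ and }\bar x .
\]
By Proposition \ref{pr:rigid}, the two points lie on different horizontal lines. At every other point of these lines, $U^*=U_*\in\{0,1\}$. Let $S$ be the open strip between the lines.

\medskip\noindent\textbf{Claim.} $\int_S\sigma\cdot D\varphi\,dx=0$ for every $\varphi\in C^\infty_c(\R^2)$.

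\begin{proof}
First let $\varphi\ge0$ be supported in a small disc around a point of $\partial S\setminus\{0,\bar x\}$. Replacing $(U,\sigma)$ by $(1-U,-\sigma)$ if necessary, we may assume that $U^*=0$ on the part of $\partial S$ in this disc. The function $T_\e=\min\{1,(U-\e)_+/\e\}$ vanishes near $\partial S\cap\supp\varphi$. Hence $\varphi T_\e\mathbf 1_S$ is an admissible test function, and
\[
\int_ST_\e\,\sigma\cdot D\varphi=-\int_S\varphi\,\sigma\cdot DT_\e\le0 .
\]
Since $\sigma=0$ on $\{U=0\}$, letting $\e\to0$ gives $\int_S\sigma\cdot D\varphi\le0$. The same argument applies to $\R^2\setminus S$. The two integrals add up to zero, so both vanish.

By linearity and a partition of unity, the claim holds whenever $\varphi$ vanishes near $0$ and $\bar x$. Finally, let $\eta_r$ be a standard cut-off equal to $1$ near these two points and supported in $\K_r\cup\K_r(\bar x)$. Then $\int\Phi(D\eta_r)\le\gamma r^{2-p}\to0$. Applying the claim to $\varphi(1-\eta_r)$ and letting $r\to0$ completes the proof.
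\end{proof}

Let $\eta=\eta(x_1)$ be a cut-off equal to $1$ on $(-R,R)$, supported in $(-2R,2R)$, with $|\eta'|\le2/R$. By approximation, the Claim can be tested with $U\eta^{p_1}$; a cut-off in $x_2$ acting outside $\overline S$ plays no role. Young's inequality gives
\[
\int_S\Phi(DU)\eta^{p_1}dx\le\gamma\int_S|\eta'|^{p_1}dx\le\gamma R^{1-p_1}.
\]
Letting $R\to\infty$, we find that $U$ is constant in $S$. But $U$ tends to $0$ at some points of $\partial S$ and to $1$ at others. This contradiction proves \eqref{gap}. \qed

\section{A Singular Block}\label{sec:block}

Assume $p_1<p_2$, and fix $c_j\in(0,1]$ such that
\begin{equation}\label{beta}
\beta:=\sum_j\frac{c_j}{p_j}>\frac1{p_1'},\qquad\text{with }c_2=1\text{ if }N=2.
\end{equation}
If $c_j<1$, let $C_j\subset[0,1]$ be the symmetric self-similar Cantor set of dimension $1-c_j$. If $c_j=1$, let $C_j=\{0\}$. Put $C=\prod_jC_j$ and $F=\{0\}\times C$. Then $0\in F$ and $\Hh^{N-1}(F)=0$. In this section the constants in $\lesssim$ and $\approx$ depend only on $N$, the $p_i$ and the $c_j$.

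\begin{propo}\label{pr:block}
There are $u\in W^{1,\bp}_{loc}(\R^N)\cap L^\infty_{loc}$, a divergence-free field $\sigma$, and a function $\lambda\in L^1_{loc}$ with $\lambda\ge1$, such that:

\textup{(a)} $u=x_1$ and $\sigma=e_1$ outside a compact set;

\textup{(b)} $u$, $Du$ and $\sigma$ are continuous outside $F$, while $u^*=1$ and $u_*=-1$ on $F$;

\textup{(c)} $|D_iu|\lesssim\lambda^{1/p_i}$, $|\sigma_i|\lesssim\lambda^{1/p_i'}$ and $\sigma\cdot Du\approx\lambda$ at every point outside $F$.
\end{propo}

Let $d_j=\operatorname{dist}(z_j,C_j)$. On each bounded gap $(a,b)$ of $C_j$ put $\delta_j=(z_j-a)(b-z_j)/(b-a)$, and elsewhere put $\delta_j=d_j$. Then $\delta_j$ is smooth outside $C_j$, with $d_j/2\le\delta_j\le d_j$ and $|\delta_j'|\le1$. For $z\notin C$ and $0<\e\le1$ set
\[
\mu(\e,z)=\min_j(\e/d_j)^{p_j}.
\]
Define $\bar\lambda(s,z)=\max\{1,\mu(1-s^2,z)\}$ for $|s|<1$, and $\bar\lambda=1$ for $|s|\ge1$.

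\subsection{The function}
Let $q_j=p_j/p_1>1$. For $|s|<1$ put
\[
G(s,z)=s\sum_j\delta_j^{q_j}(1-s^2)^{1-q_j}.
\]
This function is $C^1$. Write $\e=1-s^2$ and $\mu=\mu(\e,z)$, so that $\mu^{-1/p_1}=\max_j(d_j/\e)^{q_j}$. Direct differentiation gives
\begin{equation}\label{G}
G_s\approx\mu^{-1/p_1},\qquad |D_jG|\lesssim\mu^{1/p_j-1/p_1},\qquad|G|\le N\e\mu^{-1/p_1}.
\end{equation}
For $z\notin C$, the map $G(\cdot,z)$ is an increasing bijection of $(-1,1)$ onto $\R$. Define $u^0$ by $x_1=G(u^0(x),z)$, and let $\mu_0(x)=\mu(1-u^0(x)^2,z)$. For $z\in C$ put $u^0=\operatorname{sign}x_1$ and $\mu_0=0$. By \eqref{G}, for $z\notin C$,
\[
D_1u^0\approx\mu_0^{1/p_1},\qquad |D_ju^0|\lesssim\mu_0^{1/p_j},\qquad |x_1|\le N(1-(u^0)^2)\mu_0^{-1/p_1}.
\]
Let $z$ approach $C$ while $x_1$ stays away from $0$. The relation $x_1=G(u^0,z)$ forces $|u^0|\to1$. Hence $\mu_0\to0$ and $Du^0\to0$. It follows that $u^0\in C^1(\R^N\setminus F)$, with $Du^0=0$ where $z\in C$.

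The set $\mathcal R=\{|x_1|\le N,\ \max_jd_j\le1\}$ contains $\{\mu_0\ge1\}$. Take $\chi\in C^\infty_c(\R^N)$ with $0\le\chi\le1$, $\chi=1$ on $\mathcal R$ and $|D\chi|\le\frac12$. Set
\[
u=x_1+\chi u^0,\qquad\lambda=\max\{1,\mu_0\}.
\]
Then $u^*=1$ and $u_*=-1$ on $F$. Outside $F$ we have
\begin{equation}\label{Du}
D_1u\approx\lambda^{1/p_1},\qquad|D_ju|\lesssim\lambda^{1/p_j},\qquad\bar\lambda(u(x),z)\approx\lambda(x).
\end{equation}
Only the last relation needs a proof. Both sides equal $1$ outside $\mathcal R$, and also where $z\in C$. Elsewhere $|u|=|x_1|+|u^0|$. With $\e=1-(u^0)^2$ this gives
\[
\e\ge1-u^2\ge\e-(N+2)|x_1|\ge\e\big(1-N(N+2)\mu_0^{-1/p_1}\big).
\]
So $1-u^2\approx\e$ when $\mu_0$ is large, and otherwise both sides of the relation are comparable to $1$. Note also that $(u(x),z)\in[-1,1]\times C$ only if $x\in F$.

\subsection{Transport along a level set}

\begin{lemma}\label{lem:transport}
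Let $0<\e\le1$ and $\lambda_\e=\max\{1,\mu(\e,\cdot)\}$. There is a smooth field $X^\e$ on $\R^{N-1}\setminus C$, vanishing where $\max_jd_j>6\e$, such that
\[
1+\dive X^\e\approx\lambda_\e^{1/p_1'},\qquad|D_jX^\e_j|\lesssim\lambda_\e^{1/p_1'},\qquad|X_j^\e|\lesssim\e\lambda_\e^{1/p_1'-1/p_j}.
\]
Moreover $\int_{\{\lambda_\e>1\}}\lambda_\e^{1/p_1'}dz\lesssim1$.
\end{lemma}

\begin{proof}
\emph{One variable.} Fix $j$ and drop it from $c_j$, $d_j$, $\delta_j$. Let $\mathfrak m$ be the natural probability measure on $C_j$. For $a\in C_j$ and $\rho\le1$ we have $\mathfrak m(a-\rho,a+\rho)\approx\rho^{1-c}$. There is also $b\in(0,\frac18)$ such that each of these intervals contains an interval of length $b\rho$ on which $d\ge4b\rho$.

Take a smooth even probability density $\varphi$, supported in $(-3,3)$ and positive on $[-2,2]$. Take a smooth $\psi$ with $0\le\psi\le1$, $\psi=0$ on $[0,b]$ and $\psi=1$ on $[2b,\infty)$. For $a\in C_j$, consider the following two probability densities in $t$:
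\[
k_\rho(t,a)=\frac1\rho\varphi\Big(\frac{t-a}\rho\Big),\qquad\tilde k_\rho(t,a)=\frac{\psi(\delta(t)/\rho)\,k_\rho(t,a)}{\int\psi(\delta/\rho)\,k_\rho(\cdot,a)} .
\]
The denominator is $\approx1$. Let $f_\rho=\int k_\rho\,d\mathfrak m(a)$ and $h_\rho=\int\tilde k_\rho\,d\mathfrak m(a)$. Both are smooth probability densities. They are $\lesssim\rho^{-c}$ and vanish where $d\ge3\rho$. In addition,
\[
f_\rho\gtrsim\rho^{-c}\text{ on }\{d\le\rho\},\qquad h_\rho\gtrsim\rho^{-c}\text{ on }\{\rho/2\le d\le\rho\},\qquad h_\rho=0\text{ on }\{d\le b\rho\}.
\]
Let $\rho\le\rho'\le\min\{2\rho,1\}$. The primitives of $f_\rho-h_\rho$ and of $h_\rho-h_{\rho'}$, taken from $-\infty$ to $t$, are bounded by $\mathfrak m(t-6\rho,t+6\rho)$. Thus they are $\lesssim\rho^{1-c}$ and vanish where $d\ge6\rho$. If $C_j=\{0\}$, the primitive of $h_\rho-h_{\rho'}$ also vanishes where $d\le b\rho$, by evenness.

\emph{Products.} For $n\ge0$ let $\rho_{j,n}=\e2^{-n/p_j}$. Let $f_{j,n}(z_j)$ and $h_{j,n}(z_j)$ be the densities just defined, with $\rho=\rho_{j,n}$. Put
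\[
P_n=\prod_j\rho_{j,n}^{-c_j}=P_0\,2^{n\beta},\qquad H_n=\prod_jh_{j,n},\qquad W_n=\sum_jh_{j,n}\prod_{l\ge2,\ l\ne j}f_{l,n}.
\]
Let $S_n$ be the set where $d_j\le6\rho_{j,n}$ for all $j$ and $d_j\ge b\rho_{j,n}$ for some $j$ (we take the same $b$ for all $j$). On $S_n$ we have $\mu(\e,\cdot)\approx2^n$, so these sets have bounded overlap. The functions $H_n$ and $W_n$ are supported in $S_n$ and are $\lesssim P_n$. Moreover $W_n\gtrsim P_n$ where $2^n\le\mu<2^{n+1}$.

Changing one factor at a time and using the primitives above, we write
\[
W_n-(N-1)H_n=\dive Y_n,\qquad H_n-H_{n-1}=\dive Z_n .
\]
The $j$-th components of $Y_n$ and $Z_n$ are $\lesssim\rho_{j,n}P_n$, and their $z_j$-derivatives are $\lesssim P_n$. Both fields are supported in $S_n$. For $N\ge3$, this is because each term keeps an unchanged factor of type $h$. For $N=2$ we have $Y_n=0$, and $Z_n$ vanishes near $0$ by evenness.

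By \eqref{beta}, the numbers $\alpha_n=2^{n/p_1'}/P_n$ decrease geometrically. Hence $A_n=\sum_{l\ge n}\alpha_l\approx\alpha_n$. For a small constant $\eta>0$ define the locally finite sum
\[
X^\e=\eta\sum_{n\ge0}\alpha_nY_n+\eta(N-1)\sum_{n\ge1}A_nZ_n .
\]
Summation by parts gives
\[
1+\dive X^\e=1-\eta(N-1)A_0H_0+\eta\sum_{n\ge0}\alpha_nW_n .
\]
Since $A_0H_0\lesssim1$, we can fix $\eta$ so that the first two terms add up to at least $\frac12$. The three estimates now follow from the bounded overlap of the $S_n$. The integral bound follows from $\sum_n\alpha_n\int W_n=(N-1)A_0\lesssim1$.
\end{proof}

\subsection{The flux}
Let $(\chi_l)_{l\ge0}$ be a smooth partition of unity on $(0,1]$, with $\supp\chi_l\subset(2^{-l-1},2^{1-l})$ and $|\chi_l'|\lesssim2^l$. Put
\[
X(s,z)=\sum_l\chi_l(1-s^2)X^{2^{-l}}(z).
\]
This field is smooth outside $[-1,1]\times C$, and it vanishes for $|s|\ge1$. By Lemma \ref{lem:transport},
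\begin{equation}\label{X}
1+\dive_zX\approx\bar\lambda^{1/p_1'},\qquad|\partial_{z_j}X_j|\lesssim\bar\lambda^{1/p_1'},\qquad|X_j|+|\partial_sX_j|\lesssim\bar\lambda^{1/p_1'-1/p_j}.
\end{equation}
The field $\tilde X(x)=X(u(x),z)$ is $C^1$ outside $F$ and has compact support. Define
\[
\sigma_1=1+\sum_jD_j\tilde X_j=1+\dive_zX+\sum_j\partial_sX_j\,D_ju,\qquad\sigma_j=-D_1\tilde X_j=-\partial_sX_j\,D_1u .
\]
The terms containing $\partial_sX$ cancel in the product $\sigma\cdot Du$, so that
\[
\sigma\cdot Du=(1+\dive_zX)\,D_1u .
\]
Now (c) follows from \eqref{Du} and \eqref{X}, while (a) and (b) are clear.

For $z\notin C$, the substitution $s=u(x_1,z)$ gives $\lambda\,dx_1\approx\bar\lambda^{1/p_1'}ds$. By the integral bound in Lemma \ref{lem:transport}, $\lambda\in L^1_{loc}$. Therefore $D_iu\in L^{p_i}_{loc}$, $\sigma_i\in L^{p_i'}_{loc}$, and $\tilde X_j$, $D_1\tilde X_j$, $D_j\tilde X_j$ are integrable. Almost every line parallel to a coordinate axis misses $F$, so all these derivatives are distributional. In particular $u\in W^{1,\bp}_{loc}$ and $\dive\sigma=0$ in $\R^N$. This proves Proposition \ref{pr:block}. \qed

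\section{Solutions with Large Singular Sets}\label{sec:ex}

\subsection{States and perturbations}
A \emph{state} is a pair $Z=(\xi,\sigma)\in\R^{2N}$. Put
\[
T_\lambda Z=\big((\lambda^{1/p_i}\xi_i)_i,(\lambda^{1/p_i'}\sigma_i)_i\big),\qquad\W=\{Z:\xi\cdot\sigma=0\},
\]
\[
\D_\Lambda=\Big\{Z:\ \xi_i\ne0\ \text{ and }\ \Lambda^{-1}<\frac{\sigma_i}{|\xi_i|^{p_i-2}\xi_i}<\Lambda\ \text{ for all }i\Big\}.
\]
A \emph{$\W$-segment} is a closed segment whose endpoints differ by an element of $\W$. Let $\D^0=\D_\Lambda$, and let $\D^{n+1}$ be the union of the $\W$-segments with endpoints in $\D^n$. The set $\widehat\D_\Lambda=\bigcup_n\D^n$ is open and invariant under $T_\lambda$. On $\W$-segments $\xi\cdot\sigma$ is affine and $\Phi+\Psi$ is convex. Hence
\begin{equation}\label{coerc}
\Phi(\xi)+\Psi(\sigma)\le\Gamma(\Lambda)\,\xi\cdot\sigma\qquad\text{on }\widehat\D_\Lambda .
\end{equation}
A \emph{perturbation} in an open set $\Oo$ is a field $P=(D\varphi,\tau)$, where $\varphi$ and $\tau$ are smooth with compact support in $\Oo$ and $\dive\tau=0$. Its \emph{size} is $\|\varphi\|_\infty$. The next two lemmas are proved in the Appendix.

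\begin{lemma}\label{lem:hull}
Each compact subset of $\{\xi\cdot\sigma>0\}$ lies in $\widehat\D_\Lambda$ for some $\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:corr}
Let $\Oo$ be bounded and open, let $Z:\Oo\to\widehat\D_\Lambda$ be continuous, and let $\e>0$. Each of the following can be achieved by a perturbation $P$ in $\Oo$, of size less than $\e$, such that $Z+P$ still takes values in $\widehat\D_\Lambda$.

\textup{(a)} $|\{Z+P\notin\D_\Lambda\}|<\e$.

\textup{(b)} $(Z+P)(y)=Z_*$, where $y\in\Oo$ is a given point and $Z_*$ is a given state in the connected component of $Z(y)$ in $\widehat\D_\Lambda$.
\end{lemma}

\subsection{The iteration}
Let $(u^b,\sigma^b)$ be the block of Proposition \ref{pr:block}. Write $Z^b=(Du^b,\sigma^b)$ and $Z_0=(e_1,e_1)$. By (c), the states $T_{1/\lambda(x)}Z^b(x)$ lie in a compact subset of $\{\xi\cdot\sigma>0\}$. Since $\lambda\ge1$, Lemma \ref{lem:hull} gives $\Lambda$ and $\delta>0$ such that
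\begin{equation}\label{robust}
Z^b(x)+Z'\in\widehat\D_\Lambda\qquad\text{for all }x\notin F\text{ and }|Z'|<\delta .
\end{equation}
In particular $Z_0\in\widehat\D_\Lambda$.

Starting from $(u_0,\sigma_0)=(x_1,e_1)$ and $F_0=\emptyset$, we construct pairs $(u_n,\sigma_n)$ on $\R^N$ and compact sets $F_n\subset\Omega$. Each pair is $(x_1,e_1)$ plus finitely many perturbations and rescaled blocks, all compactly supported in $\Omega$. Each $F_n$ is a finite union of copies of $F$. Outside $F_n$, the field $Z_n=(Du_n,\sigma_n)$ is continuous with values in $\widehat\D_\Lambda$. For $n\ge1$ we also require $|\{x\in\Omega:Z_n\notin\D_\Lambda\}|<2^{-n}$. Step $n$ has two parts.

\emph{Insertion.} Choose any $y^n\in\Omega\setminus F_{n-1}$, and any ball $B_n\subset\Omega\setminus F_{n-1}$ centred at $y^n$ with $|B_n|<2^{-n}$. The set $\R^N\setminus F_{n-1}$ is connected, because $\Hh^{N-1}(F_{n-1})=0$. So $Z_{n-1}(y^n)$ lies in the component of $Z_0$. By Lemma \ref{lem:corr}(b), a perturbation in $B_n$ of size less than $2^{-n}$ makes the state at $y^n$ equal to $Z_0$. Then add to the current pair
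\[
\Big(r(u^b-x_1)\big(\tfrac{x-y^n}r\big),\ (\sigma^b-e_1)\big(\tfrac{x-y^n}r\big)\Big).
\]
Here $r$ is so small that the first entry is less than $2^{-n}$ in modulus, and the support lies in the part of $B_n$ where the state is within $\delta$ of $Z_0$. By \eqref{robust} the new field has values in $\widehat\D_\Lambda$. Set $F_n=F_{n-1}\cup(y^n+rF)$. The new function is discontinuous at every point of $F_n$.

\emph{Correction.} Choose an open set $\Oo\subset\Omega\setminus F_n$ containing all points of $\Omega\setminus F_n$ where the state is not in $\D_\Lambda$. For $n\ge2$ we can arrange that $|\Oo|<2^{2-n}$. Apply Lemma \ref{lem:corr}(a) in $\Oo$ with $\e=2^{-n}$. The result is $(u_n,\sigma_n)$.

The functions $u_n$ converge uniformly to some $u$. The difference $u_n-u_{n-1}$ is continuous outside $F_n\setminus F_{n-1}$. Hence $u-u_n$ is continuous at each point of $F_n$, and $u$ is continuous at each point outside $\bigcup_nF_n$. Therefore
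\begin{equation}\label{Sigma}
\Sigma(u)=\bigcup_nF_n .
\end{equation}
For $n\ge2$, the fields $Z_n$ and $Z_{n-1}$ differ on a set of measure at most $5\cdot2^{-n}$. By the Borel--Cantelli lemma, for almost every $x\in\Omega$ the sequence $Z_n(x)$ is eventually constant, with value in $\D_\Lambda$.

Since $u_n-x_1$ and $\sigma_n-e_1$ have compact support in $\Omega$ and $\dive\sigma_n=0$,
\[
\int_\Omega\sigma_n\cdot Du_n\,dx=\int_\Omega\sigma_n\cdot e_1\,dx=|\Omega| .
\]
By \eqref{coerc}, $Du_n$ and $\sigma_n$ are bounded in their natural spaces. So their pointwise limits are also weak limits. We conclude that $u\in W^{1,\bp}(\Omega)$ has boundary value $x_1$, that $\sigma=\lim\sigma_n$ is divergence free, and that $(Du,\sigma)\in\D_\Lambda$ almost everywhere. Thus $u$ is a bounded weak solution of \eqref{ell} with
\[
a_i=\frac{\sigma_i}{|D_iu|^{p_i-2}D_iu}\in[\Lambda^{-1},\Lambda].
\]

\subsection{End of the proof of Theorem \ref{th:plane}}
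Take $c_2=1$, so that $F=\{0\}$. Condition \eqref{beta} reads $1/p_1+1/p_2>1$. Let $y^1,y^2,\dots$ enumerate $E$ without repetitions, and omit the insertions once a finite $E$ is exhausted. By \eqref{Sigma}, $\Sigma(u)=E$. The converse and \eqref{gap} were proved in Section \ref{sec:plane}. \qed

The same construction with all $c_j=1$ realizes every countable set as a singular set in any dimension, provided $p_1<p_2$ and $p<N$.

\subsection{Proof of Theorem \ref{th:sharp}}
For small $\eta>0$ take
\[
c_j=1\ \ (2\le j\le\ell),\qquad c_{\ell+1}=\kappa-\ell+\eta,\qquad c_j=\eta\ \ (j>\ell+1).
\]
Then $\beta=1/p_1'+\eta\sum_{j>\ell}1/p_j$, so \eqref{beta} holds. The product of the measures $\mathfrak m$ gives mass $\lesssim r^{s}$ to the sets $\K_r(y)$, and mass $\lesssim r^{s'}$ to Euclidean balls of radius $r$, where
\[
s=p\sum_j\frac{1-c_j}{p_j}=N-p-O(\eta),\qquad s'=\sum_j(1-c_j)=N-\kappa-O(\eta).
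\]
By the mass distribution principle, every copy $y+rF$ has $\dim_\bp\ge s$ and $\dim\ge s'$. Multiplying the measure by $dt$ shows that the product of such a copy with a time interval has $\dim_\bp\ge s+p$.

Fix a countable base of open sets of $\Omega$. Since $F_{n-1}$ is closed and nowhere dense, we can choose $B_n$ inside the $n$-th of them. By \eqref{Sigma}, every open subset of $\Omega$ then contains a copy of $F$ lying in $\Sigma(u)$. It remains to take $\eta$ small. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:hull}}
The sets $\widehat\D_\Lambda$ are open and increase with $\Lambda$. Their union $\widehat\D$ contains every $\W$-segment with endpoints in $\widehat\D$. So it suffices to show that each state with $\xi\cdot\sigma>0$ belongs to $\widehat\D$.

First consider $Z=(\xi,a\xi)$ with $a>0$ and $\xi\ne0$. Let $I=\{i:\xi_i=0\}$, choose $l\notin I$, and put
\[
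W=\Big(\sum_{i\in I}e_i+e_l,\ \sum_{i\in I}e_i-(\#I)\,e_l\Big)\in\W .
\]
For small $t>0$, both states $Z\pm tW$ satisfy $\xi_i\sigma_i>0$ for every $i$. They therefore lie in some $\D_\Lambda$, and $Z\in\widehat\D$.

Now let $\xi\cdot\sigma>0$. For $0<a<b$ and $\theta\in(0,1)$ put
\[
A=\sigma-a\xi,\qquad B=b\xi-\sigma,\qquad\xi^+=\frac{A}{\theta(b-a)},\qquad\xi^-=\frac{B}{(1-\theta)(b-a)} .
\]
Then $(\xi,\sigma)=\theta(\xi^+,b\xi^+)+(1-\theta)(\xi^-,a\xi^-)$. The two states on the right differ by an element of $\W$ exactly when $t=(1-\theta)/\theta$ solves
\[
b|A|^2t^2-(a+b)(A\cdot B)\,t+a|B|^2=0 .
\]
As $a\to0$ and $b\to\infty$, the cosine of the angle between $A$ and $B$ tends to $\xi\cdot\sigma/(|\xi||\sigma|)>0$, while $4ab/(a+b)^2\to0$. So for suitable $a$ and $b$ the equation has a positive root, and $(\xi,\sigma)\in\widehat\D$. \qed

\subsection{Plane waves}

\begin{lemma}\label{lem:wave}
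Let $\Oo$ be bounded and open, $y\in\Oo$, $W\in\W$ and $\alpha_1,\alpha_2,\e>0$. There is a perturbation $P$ in $\Oo$, of size less than $\e$, whose values are within $\e$ of the segment $[-\alpha_1W,\alpha_2W]$, and with $P(y)=\alpha_2W$. Moreover $P=-\alpha_1W$ and $P=\alpha_2W$ on two open sets whose union has measure greater than $|\Oo|-\e$.
\end{lemma}

\begin{proof}
Write $W=(a\mathbf n,\mathbf b)$ with $|\mathbf n|=1$ and $\mathbf b\cdot\mathbf n=0$. Let $h$ be smooth and periodic, with $-\alpha_1\le h'\le\alpha_2$ and $h'=\alpha_2$ near $0$. We require $h'\in\{-\alpha_1,\alpha_2\}$ on intervals that fill all but a small part of the period. Let $\chi\in C_c^\infty(\Oo)$, with $0\le\chi\le1$, be equal to $1$ on an open set of nearly full measure containing $y$. Put
\[
g=k^{-1}\chi\,h\big(k(x-y)\cdot\mathbf n\big),\qquad\varphi=ag,\qquad\tau=(\mathbf n\cdot Dg)\mathbf b-(\mathbf b\cdot Dg)\mathbf n .
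\]
Then $\dive\tau=0$ and $P=\chi h'W+O(1/k)$, with no error term on the open set where $\chi=1$. Take $k$ large.
\end{proof}

\subsection{Proof of Lemma \ref{lem:corr}}
(a) First let $Z\in\D^n$ be constant, and argue by induction on $n$. For $n=0$ take $P=0$. If $Z\in\D^n\setminus\D^{n-1}$, then $Z$ is interior to a $\W$-segment with endpoints in $\D^{n-1}$. This segment lies in the open set $\widehat\D_\Lambda$. Apply Lemma \ref{lem:wave}, and then the induction hypothesis on the two open sets where the new state equals an endpoint.

Now let $Z$ be continuous, and let $\e'>0$. For $y\in\Oo$, let $P_y$ be the perturbation just obtained for the constant $Z(y)$ in the unit ball, with $\e'$ in place of $\e$. The range of $Z(y)+P_y$ is a compact subset of $\widehat\D_\Lambda$. On a compact set that misses less than $2\e'$ of the ball, the range is a compact subset of $\D_\Lambda$. By continuity, for all small $r$ the field $Z+P_y((\cdot-y)/r)$ has the corresponding properties in $B_r(y)$. By Vitali's theorem, finitely many disjoint balls of this kind cover $\Oo$ up to measure $\e'$. Add the corresponding perturbations and take $\e'$ small.

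(b) Join $Z(y)$ to $Z_*$ inside $\widehat\D_\Lambda$ by a polygon whose edges are parallel to the coordinate axes of $\R^{2N}$. These directions belong to $\W$. For each edge $W$ in turn, apply Lemma \ref{lem:wave} in a small ball around $y$, with $\alpha_2=1$ and with $\alpha_1$ and $\e$ small. This moves the state at $y$ to the next vertex and keeps all values in $\widehat\D_\Lambda$. \qed

\end{document}
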